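# Beyond Roundy's 98%: The Approximability of Multi-Echelon Lot Sizing

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the classical multi-echelon lot-sizing problem, items in an acyclic production/distribution network face constant demand. The goal is to minimize the long-run average setup and holding cost over all policies. Roundy (1985, 1986) showed that power-of-two policies come within a factor $\rho=1/(\sqrt2\ln 2)\approx1.0201$ of optimal. We prove three results.

1. Every network admits a polynomial-time approximation with a ratio smaller than $\rho$ by an absolute constant, even with submodular joint setup costs.
2. One-warehouse multi-retailer, serial, assembly and distribution systems, and all networks of bounded treewidth, admit polynomial-time approximation schemes when setup costs are additive.
3. General networks admit no such scheme unless P = NP.

The starting point is the alignment of frequency classes that Segev introduced for warehouse lot scheduling.

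## 1. Introduction

### 1.1 The problem

We use the model of Roundy [R86], in the generality of Federgruen, Queyranne and Zheng [FQZ]. The items form the node set $V$ of a directed acyclic graph, and $n=|V|$.

- An arc $(i,j)$ means that ordering one unit of $j$ instantly consumes $\lambda_{ij}>0$ units of $i$.
- Item $i$ has external demand rate $d_i\ge0$ and echelon holding cost rate $h_i\ge 0$. Its total demand rate is $D_i=d_i+\sum_j\lambda_{ij}D_j$.
- Ordering the set $U\subseteq V$ at one instant costs $K(U)$. The function $K$ is monotone and submodular, with $K(\emptyset)=0$. Setup costs are *additive* if $K(U)=\sum_{i\in U}K_i$.

A *policy* specifies the quantity $X_i(t)$ of each item ordered during $[0,t]$, with finitely many orders in every bounded interval. It must satisfy
$$X_i(t)\ge d_it+\sum_j\lambda_{ij}X_j(t)\qquad\text{for all } i \text{ and } t\ge0 .$$
It pays the setup costs, and it pays holding cost at rate $\sum_ih_i(X_i(t)-D_it)$. Its cost is the limit superior of its average cost on $[0,t)$. We write $\mathrm{OPT}$ for the infimum over **all** policies. No stationarity, nestedness or periodicity is assumed.

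All data are rational, and $K$ is given by a value oracle. The input size $|I|$ includes a bound on the bit length of the values of $K$. We make the usual nondegeneracy assumptions: $K(\{i\})>0$ for all $i$, and every node lies on a directed path (possibly a single node) from a node with $h>0$ to a node with $d>0$.

The *one-warehouse multi-retailer* (OWMR) problem has additive setup costs and only the arcs $(0,j)$, from a warehouse $0$ to the retailers. The *joint replenishment problem* (JRP) is equivalent to its special case in which $h_j=0$ at every retailer.

### 1.2 Previous results

Roundy proved the guarantee $\rho$ for OWMR [R85] and for general networks [R86]; see also Maxwell and Muckstadt [MM]. It was extended to submodular setup costs by Federgruen and Zheng [FZ92, FZ95] and by Federgruen, Queyranne and Zheng [FQZ]. Teo and Bertsimas [TB] rederived it by randomized rounding.

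Approximation schemes are known within restricted classes of policies: integer-ratio policies for OWMR (Lu and Posner [LP]) and fixed-interval policies for the JRP (Segev [S23]).

Against the unrestricted optimum, the only improvement on $\rho$ that I know of concerns the JRP. Segev [S25] gave a $(1+\varepsilon)$-approximation for it in time $2^{\tilde O(1/\varepsilon^4)}|I|^{O(1)}$, following a discrete-time scheme of Nonner and Sviridenko [NS]. To my knowledge, $\rho$ has remained the best guarantee for OWMR, for serial, assembly and distribution systems, for the submodular JRP, and for general networks.

The hardness results I know of either restrict the policy to fixed intervals [CY, TY] or use time-varying data [AJR].

### 1.3 New results

**Theorem 1.** There is a deterministic polynomial-time algorithm that, for every acyclic network and every monotone submodular $K$, computes a policy of cost at most $(\rho-10^{-176})\,\mathrm{OPT}$.

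**Theorem 2.** Suppose that setup costs are additive, and let $0<\varepsilon\le1$.

- (a) For fixed $w$ and $\varepsilon$, a policy of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be computed in polynomial time whenever the underlying undirected graph has treewidth at most $w$. This covers serial, assembly and distribution systems of any depth.
- (b) For OWMR, such a policy can be computed in time $2^{O(1/\varepsilon^4)}|I|^{O(1)}$.

**Theorem 3.** There is a constant $\varepsilon_0>0$ such that approximating $\mathrm{OPT}$ within a factor $1+\varepsilon_0$ is NP-hard in each of these cases:

- (a) two-level networks with additive setup costs;
- (b) networks with no arcs and submodular setup costs (the submodular JRP).

Thus, if P ≠ NP, the approximation threshold of the general problem lies strictly between $1$ and $\rho$, and neither hypothesis of Theorem 2(a) can be dropped. We do not determine the threshold. Theorem 1 is qualitative: its gain is tiny and the constant in its running time is huge.

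### 1.4 Method

In his work on the economic warehouse lot scheduling problem, Segev [S24] groups items into frequency classes and aligns each class with two grids. A class may order only on its fine grid, and it must run out of stock on its coarse grid. There the classes are guessed and their width grows with $n$, so the running time is exponential in $n$.

We use the same two-grid alignment, but we read the classes off Roundy's relaxation. Dual prices and a shifting argument in the style of Hochbaum and Maass [HM] show that classes of *constant* width suffice. The problem then splits into independent problems with a constant number of periods (Section 3). This leads to Theorem 2.

Theorem 1 needs a second idea. Power-of-two rounding already beats $\rho$ unless the relaxation is almost tight. If it is almost tight, a good policy orders most items at almost constant intervals, but with unknown phases. The *differences* between order times do not depend on the phases. We use them to show that a good phase-free solution exists, and we find one by submodular minimization (Section 4).

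## 2. Schedules and the relaxation

The material in this section is essentially from [R86, FQZ, FZ95]. We include proofs in the form we need.

### 2.1 Schedules

A *schedule* $S$ of length $\Lambda$ assigns to each node a $\Lambda$-periodic set $S_i\subset\mathbb R$ of order times. Each $S_i$ contains $0$ and has finitely many points per period. A *gap* of $i$ is an interval $[\tau,\tau')$ between consecutive points of $S_i$. Put
$$U_\tau=\{i:\tau\in S_i\},\qquad p_i(t)=\max\{\tau\in S_i:\tau\le t\}.$$

A *route* is a directed path $r=(i_1,\dots,i_\ell)$ with $\ell\ge1$. Define
$$\mu_r=\lambda_{i_1i_2}\cdots\lambda_{i_{\ell-1}i_\ell}\,d_{i_\ell},\qquad H_r=\tfrac12h_{i_1}\mu_r,\qquad p_r=p_{i_1}\circ\cdots\circ p_{i_\ell}.$$
Thus $p_r(t)$ is the latest time at which material can enter $r$ and still meet demand at time $t$. Each $p_i$ is nondecreasing and satisfies $p_i(t)\le t$. Hence **omitting factors from $p_r$ can only increase it**.

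Write $\langle f\rangle$ for the average of a periodic function $f(t)$. Sums preceded by $1/\Lambda$ range over one period. The cost of a schedule is
$$C(S)=\frac1\Lambda\sum_\tau K(U_\tau)+\sum_r2H_r\langle t-p_r(t)\rangle .$$

**Lemma 1.** Every schedule $S$ determines a policy of cost at most $C(S)$, and $\mathrm{OPT}=\inf_SC(S)$.

*Proof.* For $t\in[0,\Lambda)$ let
$$X_i^\circ(t)=\sum_{r\text{ starting at }i}\mu_r\,\bigl|\{s\in[0,\Lambda):p_r(s)\le t\}\bigr| .$$
Let $\nu$ be the first point of $S_i$ after $t$. Since $p_i(s)\le t$ if and only if $s<\nu$,
$$X_i^\circ(t)=d_i\nu+\sum_j\lambda_{ij}X_j^\circ(\nu^-).\tag{1}$$
So $X^\circ$ is feasible and orders $i$ only at points of $S_i$. It ends with $X_i^\circ(\Lambda^-)=D_i\Lambda$, so it can be repeated. Its holding cost is the one in $C(S)$, because $D_i$ is the sum of $\mu_r$ over the routes starting at $i$, and
$$\int_0^\Lambda\bigl(|\{s\in[0,\Lambda):p_r(s)\le t\}|-t\bigr)\,dt=\int_0^\Lambda(s-p_r(s))\,ds .$$

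Conversely, take any policy $X$ and any $\Lambda>0$. Since $D_i>0$, every item is ordered at time $0$, so the order times in $[0,\Lambda)$ define a schedule $S$. Feasibility just before $\nu$ shows that $X$ satisfies (1) with "$\ge$". Induction from the sinks gives $X\ge X^\circ$ on $[0,\Lambda)$. Hence the average cost of $X$ on $[0,\Lambda)$ is at least $C(S)$. ∎

Our algorithms output schedules, described by a period and a list of order times for each item.

### 2.2 The relaxation

For $k\in\mathbb R^V$ write $k(U)=\sum_{i\in U}k_i$. Let $\mathcal B$ be the polytope of all $k\ge0$ with $k(U)\le K(U)$ for every $U$. For $T\in\mathbb R_{>0}^V$ put $T_r=\max_{i\in r}T_i$ and
$$F(T)=\max_{k\in\mathcal B}\sum_i\frac{k_i}{T_i}+\sum_rH_rT_r,\qquad \mathrm{LB}=\min_TF(T).$$
Let $\Phi(U)=\sum_{r\subseteq U}H_r$. This function is monotone and supermodular. It can be evaluated in polynomial time by summing path weights in topological order.

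**Lemma 2.** A minimizer $T$ of $F$, with all $T_i^2$ rational, can be computed in polynomial time. There exist $k\in\mathcal B$ and numbers $x_{ri}\ge0$ for $i\in r$ such that, with $\eta_i=\sum_{r\ni i}x_{ri}$:

- (a) $k(U)=K(U)$ for every level set $U=\{i:T_i\le z\}$;
- (b) $\sum_{i\in r}x_{ri}=H_r$, and $x_{ri}>0$ only if $T_i=T_r$;
- (c) $k_i=\eta_iT_i^2$.

Consequently $\sum_ik_i/T_i=\sum_i\eta_iT_i=\sum_rH_rT_r=\mathrm{LB}/2$.

*Proof.* Let $A_z=\{i:T_i\le z\}$. Then $\sum_ik_i/T_i=\int_0^\infty k(A_z)z^{-2}dz$. The greedy vector of $\mathcal B$ is tight on all the sets $A_z$. So every maximizing $k$ satisfies (a), and
$$F(T)=\int_0^\infty\bigl(K(A_z)z^{-2}+\Phi(V)-\Phi(A_z)\bigr)\,dz .$$

Let $A(\theta)$ be the largest minimizer of the submodular function $K-\theta\Phi$. Since $\Phi$ is monotone, $A(\theta)$ grows with $\theta$. By nondegeneracy it grows from $\emptyset$ to $V$. It has at most $n$ breakpoints, all rational. The standard line-intersection search finds them with $O(n)$ submodular minimizations, each of which takes polynomial time [GLS]. Setting $T_i^2=\min\{\theta:i\in A(\theta)\}$ minimizes the integrand for every $z$.

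Finally, $F(T)$ is the maximum of $\sum_i(k_i/T_i+\eta_iT_i)$ over all $k\in\mathcal B$ and all $x\ge0$ with $\sum_{i\in r}x_{ri}=H_r$. This expression is smooth and convex in $T$, and linear in $(k,x)$. The optimality condition $0\in\partial F(T)$ therefore gives a maximizing pair $(k,x)$ at which the gradient in $T$ vanishes. Maximality gives (a) and (b), and the vanishing gradient gives (c). ∎

We fix $T,k,x,\eta$ from now on. The algorithms need only $T$.

**Power-of-two rounding** [R86, FQZ, TB]. Choose $\theta$ uniformly in $[0,1)$. Round each $T_i$ to the logarithmically nearest $T_i'\in2^{\theta+\mathbb Z}$, and put $S_i=T_i'\mathbb Z$. These sets are nested, so by (a) and (b) the cost is $\sum_i(k_i/T_i'+\eta_iT_i')$. Its expectation is $\rho\,\mathrm{LB}$. Trying rational bases on a fine grid gives, in polynomial time, a schedule of cost at most
$$(\rho+10^{-177})\,\mathrm{LB}.\tag{2}$$

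## 3. Frequency classes and alignment

Partition $(0,\infty)$ into intervals, indexed in increasing order by $b$. The *class* $V_b$ consists of the nodes whose $T_i$ lies in interval $b$. Let $R_b$ be the set of routes whose $T_r$ lies in interval $b$. We ignore empty classes, and write $V_{<b}$ and $V_{\le b}$ for the obvious unions.

For $U\subseteq V_b$ define
$$K_b(U)=K(U\cup V_{<b})-K(V_{<b}),\qquad g(U)=K_b(U)-k(U).$$
Both functions are submodular and vanish at $\emptyset$, and $K_b$ is monotone. By Lemma 2(a), $g\ge0$ and $K_b(V_b)=k(V_b)$. By Lemma 2(b), whenever $x_{ri}>0$ we have $r\in R_b$ if and only if $i\in V_b$. In particular $\sum_{r\in R_b}H_r=\eta(V_b)$.

The *class problem* schedules only the nodes of $V_b$. **In it, each route of $R_b$ keeps its weight, but its nodes outside $V_b$ are deleted.** With this convention, put
$$C_b(S)=\frac1\Lambda\sum_\tau K_b(U_\tau)+\sum_{r\in R_b}2H_r\langle t-p_r(t)\rangle .$$
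Let $\mathrm{OPT}_b=\inf_SC_b(S)$ and $\mathrm{LB}_b=2\sum_{i\in V_b}\eta_iT_i$. Then $\sum_b\mathrm{LB}_b=\mathrm{LB}$.

**Lemma 3.** We have $\sum_b\mathrm{OPT}_b\le\mathrm{OPT}$. Moreover, every schedule of $V_b$ satisfies $C_b(S)=\mathrm{LB}_b+\Delta_1+\Delta_2+\Delta_3$, where
$$\Delta_1=\frac1\Lambda\sum_\tau g(U_\tau),\qquad\Delta_2=\sum_{r\in R_b}\sum_{i\in r}2x_{ri}\langle p_i-p_r\rangle,\qquad\Delta_3=\frac1\Lambda\sum_{i\in V_b}\eta_i\sum_{\text{gaps of }i}(L-T_i)^2 .$$
Here $L$ denotes the length of a gap. All three terms are nonnegative, so $\mathrm{LB}_b\le \mathrm{OPT}_b$ and $\mathrm{LB}\le\mathrm{OPT}$.

*Proof.* By submodularity,
$$K(U)=\sum_b\bigl(K(U\cap V_{\le b})-K(U\cap V_{<b})\bigr)\ge\sum_bK_b(U\cap V_b).$$
Deleting nodes from a route increases $p_r$. So every schedule of $V$ costs at least the sum of the class costs of its restrictions.

For the identity, substitute $K_b=g+k$, $H_r=\sum_ix_{ri}$ and $t-p_r=(t-p_i)+(p_i-p_r)$. Apart from $\Delta_1$ and $\Delta_2$, a gap of $i$ of length $L$ contributes
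$$k_i+\eta_iL^2=2\eta_iT_iL+\eta_i(L-T_i)^2 .$$
Sum over the gaps and divide by $\Lambda$. ∎

Let $P$ be an integer multiple of $\gamma$. A schedule is *$(\gamma,P)$-aligned* if it has length $P$ and all its order times lie in $\gamma\mathbb Z$.

**Lemma 4 (alignment).** Some $(\gamma,P)$-aligned schedule of $V_b$ has class cost at most
$$\mathrm{OPT}_b+k(V_b)/P+2\gamma\,\eta(V_b).$$

*Proof.* Take any schedule $S$ of $V_b$, and choose $s$ uniformly in one period. Let $\psi(t)=\max\{0,\gamma\lfloor(t-s)/\gamma\rfloor\}$. Define an aligned schedule $S'$ by
$$S_i'\cap[0,P)=\psi\bigl(S_i\cap(-\infty,s+P)\bigr).$$

The order at time $0$ costs $k(V_b)$. Since $K_b$ is subadditive, the other orders in $[0,P)$ cost no more than the orders of $S$ in $[s,s+P)$.

Since $\psi$ is nondecreasing, $p_i'(\psi(t))\ge\psi(p_i(t))$ for all $t<s+P$. Composing along a route, for $t\in[s,s+P)$ we get
$$p_r'(t-s)\ge p_r'(\psi(t))\ge\psi(p_r(t))\ge p_r(t)-s-\gamma .$$
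So the delay on a route grows by at most $\gamma$, however long the route is.

Taking expectations gives $\mathbb E\,C_b(S')\le C_b(S)+k(V_b)/P+2\gamma\eta(V_b)$. There are finitely many aligned schedules, and $S$ was arbitrary. ∎

**Geometric classes.** Let $M=2^m$ with $m\ge2$. For an offset $a\in\{0,\dots,m-1\}$, put $\gamma_b=2^aM^b$ for $b\in\mathbb Z$, and use the intervals $[\gamma_b,\gamma_{b+1})$. Call a schedule of $V_b$ simply *aligned* if it is $(\gamma_b,\gamma_{b+1})$-aligned. Put
$$\beta_b=k(V_b)/\gamma_{b+1}+\gamma_b\,\eta(V_b).$$

**Lemma 5.**

- (a) If every class has an aligned schedule, the combined schedule costs exactly $\sum_bC_b$.
- (b) One can find in polynomial time an offset with $\sum_b\beta_b\le\frac{3}{2m}\mathrm{LB}$.

*Proof.* (a) Every node of $V_{<b}$ orders at all points of $\gamma_b\mathbb Z$, and hence whenever a node of $V_b$ orders. If $b$ is the highest class that meets $U_\tau$, then $U_\tau\supseteq V_{<b}$, so $K(U_\tau)=\sum_{b'}K_{b'}(U_\tau\cap V_{b'})$.

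If $i\in V_b$ and $v\in V_{<b}$, then $S_i\subseteq S_v$, so $p_i\circ p_v=p_v\circ p_i=p_i$. Deleting the lower-class nodes from a route of $R_b$ therefore leaves $p_r$ unchanged.

(b) For $i\in V_b$ let $y_i=T_i/\gamma_b$. Then $\sum_b\beta_b=\sum_i\eta_iT_i\,(y_i/M+1/y_i)$. As $a$ varies, $y_i$ takes the values $\varphi,2\varphi,\dots,2^{m-1}\varphi$ for some $\varphi\in[1,2)$. The sum of $y_i/M+1/y_i$ over these values is at most $\varphi+2/\varphi\le3$. So the bound holds on average over $a$.

We can try every offset, because $k(V_b)=K_b(V_b)$ and $\eta(V_b)=\Phi(V_{\le b})-\Phi(V_{<b})$ are computable. ∎

When treating one geometric class, we measure time in units of $\gamma_b$. This divides $T$ by $\gamma_b$, multiplies $h,H,x,\eta$ by $\gamma_b^2$, and multiplies every cost rate by $\gamma_b$. So we may assume that $\gamma_b=1$ and that $1\le T_i<M$ on $V_b$.

The cost of an aligned schedule is then easy to compute. Work in the subnetwork induced by $V_{\le b}$, and let the nodes of $V_{<b}$ order at every integer. For $t=0,\dots,M-1$ define
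$$h_j'=h_j+\sum_i\lambda_{ij}h_i',\qquad c_j(t)=h_j'\,(t-p_j(t))+\sum_i\lambda_{ij}\,c_i(p_j(t)).\tag{3}$$
Unrolling the recursion shows that $d_jc_j(t)$ is the sum of $2H_r(t-p_r(t))$ over the routes of the subnetwork that end at $j$. Routes inside $V_{<b}$ contribute zero. The other routes form $R_b$, and for them $p_r$ is constant on $[t,t+1)$. Hence
$$M\,C_b(S)=\sum_{t=0}^{M-1}K_b(U_t\cap V_b)+\sum_{j\in V_{\le b}}d_j\sum_{t=0}^{M-1}c_j(t)+M\eta(V_b).\tag{4}$$

## 4. Beating $\rho$ on every network

**Proposition 6.** For each geometric class one can compute, in time polynomial in $|I|$ and $M$, an aligned schedule of class cost at most
$$\Bigl(1+\frac3{2M}\Bigr)\mathrm{LB}_b+\beta_b+2^{14}M^7\,(\mathrm{OPT}_b-\mathrm{LB}_b).$$

*Proof of Theorem 1 from Proposition 6.* By Lemmas 3 and 5, we obtain a schedule of cost at most
$$\Bigl(1+\frac3{2M}+\frac3{2m}\Bigr)\mathrm{LB}+2^{14+7m}(\mathrm{OPT}-\mathrm{LB}).\tag{5}$$
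Take $m=80$, and return the cheaper of this schedule and the power-of-two schedule. Let $\xi=2^{-584}$, so that $\xi>1.5\cdot10^{-176}$.

If $\mathrm{OPT}\le(1+\xi)\mathrm{LB}$, then (5) is at most $(1.01876+2^{-10})\,\mathrm{LB}<1.02\,\mathrm{OPT}$. This suffices, because $\rho>1.0201$.

Otherwise, (2) is at most $\frac{\rho+10^{-177}}{1+\xi}\,\mathrm{OPT}\le(\rho-\xi+10^{-177})\,\mathrm{OPT}\le(\rho-10^{-176})\,\mathrm{OPT}$. ∎

The rest of this section proves Proposition 6. We take $\gamma_b=1$. All nodes and routes are those of the class problem.

### 4.1 The algorithm

We ask each route $r$ to be ordered in full near every multiple of $T_r$, and we charge a penalty for every request that is refused.

Let $Z=\{1/M,2/M,\dots,M-1\}$. For $z\in Z$, let $R(z)$ be the set of routes $r$ such that $jT_r\in[z,z+1)$ for some integer $j$. For $U\subseteq V_b$ define
$$\Pi_z(U)=K_b(U)+M^2\sum_{r\in R(z),\ r\not\subseteq U}H_r .$$

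The indicator of $r\not\subseteq U$ is a submodular function of $U$, so $\Pi_z$ is submodular. It can also be evaluated in polynomial time. Membership in $R(z)$ depends only on $T_r$, whose square is rational. With $U'=U\cup V_{<b}$, the routes $r\subseteq U$ with $T_r=y$ have total weight
$$\Phi(\{i\in U':T_i\le y\})-\Phi(\{i\in U':T_i<y\}).$$

**Algorithm.**

1. For every $z\in Z$, compute a minimizer $U(z)$ of $\Pi_z$.
2. For every $u\in\{0,1/M,\dots,(M-1)/M\}$, form the aligned schedule $S^u$ that orders $V_b$ at time $0$ and orders $U(t-u)$ at each time $t=1,\dots,M-1$.
3. Return the cheapest $S^u$.

We claim that
$$C_b(S^u)\le\frac{\mathrm{LB}_b}2+\beta_b+\frac1M\sum_{t=1}^{M-1}\min_U\Pi_{t-u}(U).\tag{6}$$

Indeed, $r\in R(t-u)$ holds exactly when $t=\lfloor jT_r+u\rfloor$ for some $j$. These times, together with $0$, cut $[0,M)$ into pieces of length at most $T_r+1$. If all of $r$ is ordered at each of them, the holding cost of $r$ per period is at most $H_rM(T_r+1)$. Otherwise it is at most $2H_r\int_0^Mt\,dt=H_rM^2$, and a penalty term pays for this. Adding the cost $k(V_b)$ at time $0$ and dividing by $M$ gives (6).

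### 4.2 Comparison sets from differences of order times

Fix any schedule $S$ of $V_b$, with $\Delta_1,\Delta_2,\Delta_3$ as in Lemma 3. We use $S$ to build sets $Y(z)$ for which $\Pi_z(Y(z))$ is small on average. Put
$$\sigma=\frac1{8M},\qquad\zeta=\frac{\sigma}{4M}=\frac1{32M^2}.$$

Choose $s$ uniformly in one period of $S$. Divide the window $\Omega=[s,s+3M)$ into $24M^2$ consecutive slots of length $\sigma$. Let $W_\alpha$ be the set of nodes that order in slot $\alpha$. Define
$$Y(z)=\bigcup\bigl\{W_\alpha\cap W_{\alpha'}:\ z-4\sigma\le(\alpha'-\alpha)\sigma\le z+1+4\sigma\bigr\}.$$
Since $z\ge8\sigma$, only pairs with $\alpha<\alpha'$ occur.

Call a node $i$ *regular* if every gap of $i$ that meets $\Omega$ has length within $\zeta$ of $T_i$. Call a pair $(r,i)$ with $i\in r$ *synchronized* if $\int_\Omega(p_i-p_r)\,dt<\sigma^2$.

**Step 1: exceptions are rare.** Consider a gap of $i$ with $e=|L-T_i|>\zeta$. The probability that one of its periodic copies meets $\Omega$ is at most $(L+3M)/\Lambda$. Also $L+3M\le e+4M\le5Me^2/\zeta^2$. Therefore
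$$\sum_i\eta_i\Pr[i\text{ is not regular}]\le\frac{5M\Delta_3}{\zeta^2}=5120M^5\Delta_3.\tag{7}$$
By Markov's inequality,
$$\sum_{r,i}x_{ri}\Pr[(r,i)\text{ is not synchronized}]\le\frac{3M}{\sigma^2}\cdot\frac{\Delta_2}2=96M^3\Delta_2.\tag{8}$$

**Step 2: the penalties.** Suppose that $x_{ri}>0$, that $i$ is regular, and that $(r,i)$ is synchronized. We show that $r\subseteq Y(z)$ whenever $r\in R(z)$.

We have $T_i=T_r$. So $jT_i\in[z,z+1)$ for some $j\ge1$, and $j\le jT_i<M$. Let $\tau$ be the first order of $i$ at or after $s+\sigma$, and let $\tau'$ be the $j$-th order of $i$ after $\tau$. Applying regularity to one gap after another gives
$$\tau'\le s+\sigma+(j+1)(T_i+\zeta)<s+3M-\sigma,\qquad|\tau'-\tau-jT_i|\le j\zeta\le\sigma .$$

If $p_r(\tau+\sigma)<\tau-\sigma$, then $p_i-p_r>\sigma$ throughout $[\tau,\tau+\sigma]$, which contradicts synchronization. So $p_r(\tau+\sigma)\ge\tau-\sigma$. The intermediate values in the composition $p_r(\tau+\sigma)$ are order times of the successive nodes of $r$. Hence every node $v\in r$ orders within $\sigma$ of $\tau$. The same argument applies to $\tau'$.

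These two orders of $v$ lie in $\Omega$, and their distance is within $3\sigma$ of $jT_i$. Their slots therefore satisfy $|(\alpha'-\alpha)\sigma-jT_i|\le4\sigma$. Thus $v\in Y(z)$, as claimed.

For fixed $u$, a route incurs a total penalty of at most $M^3H_r=M^3\sum_ix_{ri}$. It incurs a penalty only if every $i$ with $x_{ri}>0$ is irregular or unsynchronized with it. By (7) and (8), the expected total penalty in $\sum_t\Pi_{t-u}(Y(t-u))$ is at most
$$96M^6\Delta_2+5120M^8\Delta_3.\tag{9}$$

It remains to bound the setup cost $K_b=k+g$.

**Step 3: the additive part $k$.** Let $i\in Y(z)$ be regular. Then $i$ has two orders in $\Omega$ whose distance lies in $[z-5\sigma,z+1+5\sigma]$. This distance is a sum of $j\ge1$ gap lengths, each at least $3/4$, so $j\le4M$. It is therefore within $4M\zeta=\sigma$ of $jT_i$, and
$$z-6\sigma\le jT_i\le z+1+6\sigma .$$

This forces $j\le(M+6\sigma)/T_i$. For each $j$, it confines $z$ to an interval of length $1+3/(2M)$, which contains at most $M+2$ points of $Z$. So $i\in Y(z)$ for at most $(M+2)(M+6\sigma)/T_i\le M(M+3)/T_i$ values of $z$.

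Now choose $u$ uniformly among its $M$ values. Each $z\in Z$ equals $t-u$ for exactly one pair $(t,u)$. So a regular node contributes at most $(M+3)k_i/T_i$ to $\mathbb E_u\sum_tk(Y(t-u))$. Any other node contributes at most $Mk_i\le M^3\eta_i$. By (7),
$$\mathbb E\sum_tk(Y(t-u))\le(M+3)\frac{\mathrm{LB}_b}2+5120M^8\Delta_3.\tag{10}$$

**Step 4: the remainder $g$.** Since $g$ is nonnegative and submodular, both $g(A\cup A')$ and $g(A\cap A')$ are at most $g(A)+g(A')$. For fixed $u$, a pair $\alpha<\alpha'$ occurs in $Y(t-u)$ for at most two values of $t$. Hence
$$\sum_tg(Y(t-u))\le2\sum_{\alpha<\alpha'}\bigl(g(W_\alpha)+g(W_{\alpha'})\bigr)\le48M^2\sum_\alpha g(W_\alpha)\le48M^2\sum_{\tau\in \Omega}g(U_\tau).$$
Taking expectations,
$$\mathbb E\sum_tg(Y(t-u))\le144M^3\Delta_1.\tag{11}$$

**Conclusion.** Add (9), (10) and (11), and divide by $M$. For some $u$,
$$\frac1M\sum_t\min_U\Pi_{t-u}(U)\le\Bigl(1+\frac3M\Bigr)\frac{\mathrm{LB}_b}2+2^{14}M^7\bigl(C_b(S)-\mathrm{LB}_b\bigr).$$
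Substitute this into (6). The algorithm does not depend on $S$, so we may let $C_b(S)$ tend to $\mathrm{OPT}_b$. This proves Proposition 6. ∎

## 5. Approximation schemes

In this section setup costs are additive, so $k_i=K_i$. It suffices to obtain a factor $1+O(\varepsilon)$.

### 5.1 Bounded treewidth: proof of Theorem 2(a)

Use geometric classes with $m=\lceil3/\varepsilon\rceil$. By Lemmas 3, 4 and 5, the best aligned schedules of the classes combine into a schedule of cost at most
$$\mathrm{OPT}+2\sum_b\beta_b\le(1+\varepsilon)\mathrm{OPT}.$$
It therefore suffices to minimize (4) within a factor $1+\varepsilon$ in each class, where $M$ is now a constant.

Take a nice tree decomposition of width at most $w$ of the subnetwork on $V_{\le b}$. We use the standard form in which the root and leaf bags are empty, every arc is introduced exactly once, and every vertex is forgotten exactly once [CFK+, Ch. 7]. Let $N$ be its number of bags and let $\delta=\varepsilon/(2nN)$. Write $\lceil\cdot\rceil_\delta$ for rounding up to an integer power of $1+\delta$, with zero left unchanged.

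A state of the dynamic program records three things for each vertex $j$ of the bag:

- its order times, a subset of $\{0,\dots,M-1\}$ that contains $0$ (the whole set if $j\in V_{<b}$);
- a rounded vector $\hat c_j$ of length $M$, which is a guess for $c_j$;
- a rounded vector $y_j$ of length $M$, which accumulates the sum in (3).

The table stores the least cost paid so far in each state. The transitions are as follows.

- *Introduce $j$.* Guess its order times and $\hat c_j$, and set $y_j=0$.
- *Introduce the arc $(i,j)$.* Replace $y_j$ by $\lceil y_j+\lambda_{ij}\hat c_i\rceil_\delta$.
- *Join.* Require the guesses to agree. Add the accumulators and round up.
- *Forget $j$.* Require $\hat c_j(t)=\lceil h_j'(t-p_j(t))+y_j(p_j(t))\rceil_\delta$ for all $t$. Pay $d_j\sum_t\hat c_j(t)$. If $j\in V_b$, also pay $K_j$ for each order of $j$.

Since the network is acyclic, every choice of order times extends to exactly one consistent assignment of the vectors. All terms in (3) are nonnegative, and each is rounded at most $N$ times per vertex. Induction in topological order gives
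$$c_j\le\hat c_j\le(1+\delta)^{nN}c_j\le(1+\varepsilon)c_j .$$
So the program minimizes (4) within a factor $1+\varepsilon$.

Every positive vector entry in a consistent assignment is at least the smallest positive product $h_{i_1}\lambda_{i_1i_2}\cdots\lambda_{i_{\ell-1}i_\ell}$ along a path, and at most $2M\max_jh_j'$. Only polynomially many rounded values lie in this range. A state has at most $2M(w+1)$ such entries. Thus the number of states is polynomial for fixed $w$ and $\varepsilon$. ∎

### 5.2 One warehouse: proof of Theorem 2(b)

Let $N=\lceil5/\varepsilon\rceil$, and rescale time by a power of two so that $T_0\in[1,2)$. Use three classes: *fast* ($T_i<N^{-2}$), *middle* ($N^{-2}\le T_i<N^2$) and *slow* ($T_i\ge N^2$). The warehouse is in the middle class.

**The middle class.** Apply Lemma 4 with $\gamma=N^{-3}$ and $P=N^3$. The loss is at most $3\,\mathrm{LB}/(2N)$. Then make two changes to the warehouse orders.

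- Add an order at every multiple of $N$. This costs at most $K_0/N\le\mathrm{LB}/N$.
- Round every order down to a multiple of $1/N$. On routes that start at the warehouse this lowers $p_r$ by at most $1/N$. These routes have $T_r\ge1$, so the cost is at most $\mathrm{LB}/N$.

At most $2^{N^4}$ warehouse patterns of this form exist, and we enumerate them. Given the pattern, the retailers are independent. A gap $[\tau,\tau')$ of retailer $j$ costs
$$K_j+\bigl(H_{(j)}+H_{(0,j)}\bigr)(\tau'-\tau)^2+2H_{(0,j)}(\tau'-\tau)\bigl(\tau-p_0(\tau)\bigr).$$
So the best $(\gamma,P)$-aligned schedule of $j$ is a shortest path on $N^6+1$ grid points. We obtain class cost at most $\mathrm{OPT}_{\rm middle}+7\,\mathrm{LB}/(2N)$.

**The other classes.** Each remaining retailer orders at a constant interval $T_j'$, where
$$T_j'=\frac1{N\lceil1/(NT_j)\rceil}\quad\text{if $j$ is fast},\qquad T_j'=N\lceil T_j/N\rceil\quad\text{if $j$ is slow}.$$
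In both cases $T_j'$ is within a factor $1+1/N$ of $T_j$. Every route in these two class problems has a single node. So each of the two class costs is at most $(1+1/N)\mathrm{LB}_b$.

A fast retailer orders at every warehouse order, so $p_0\circ p_j=p_0$. A slow retailer orders only at warehouse orders, so $p_0\circ p_j=p_j$. The total cost is therefore the sum of the three class costs. By Lemma 3 it is at most $(1+5/N)\,\mathrm{OPT}$. ∎

## 6. Hardness: proof of Theorem 3

In the 3-terminal cut problem we are given a multigraph with edge set $E$ and terminals $v_0,v_1,v_2$. We may assume that it has no loops and no isolated vertices. Let $\mathrm{cut}^*$ be the least number of edges whose removal separates the terminals pairwise.

We use the following fact: **there is a constant $\kappa>0$ such that approximating $\mathrm{cut}^*$ within additive error $\kappa|E|$ is NP-hard.** It follows from the reduction of Dahlhaus et al. [DJP+]. That reduction replaces every edge of a Max-Cut instance by a gadget of constant size, and the resulting optimum is a fixed multiple of the number of original edges minus the maximum cut. Max-Cut is NP-hard to approximate within some constant factor [H], and a maximum cut contains at least half of the edges.

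### 6.1 The instance

Let $\delta=4^{-q}$ for a large constant $q$, and let $W=\delta^{-3/2}$. Put $\theta_{v_\ell}=1+\ell\delta$ for the terminals, and $\theta_v=1$ for the other vertices. The network has two levels.

- Each edge $e$ is a component with $K_e=1$, $h_e=2W$ and $d_e=0$. It has an arc with $\lambda=1$ to each of its two endpoints.
- Each vertex $v$ is a product with $d_v=1$. We set $h_v=2\delta^{-6}|E|$ for terminals and $h_v=0$ for the other vertices. With $\omega_v=W\deg(v)+h_v/2$, its setup cost is $K_v=\omega_v\theta_v^2$.

Thus the terminals strongly prefer three slightly different periods, and a component saves setups when its two products order together.

Let $C_0=2\sum_v\omega_v\theta_v$. For a schedule $S$, let $f_e$ be the number of orders of $e$ per unit time. The calculation in Lemma 3 gives
$$C(S)-C_0=\sum_ef_e+\frac1\Lambda\sum_v\omega_v\sum_{\text{gaps of }v}(L-\theta_v)^2+2W\sum_e\sum_{v\in e}\langle p_v-p_e\circ p_v\rangle .\tag{12}$$
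All terms are nonnegative. We will prove, with an absolute implied constant, that
$$\mathrm{OPT}=C_0+|E|+\mathrm{cut}^*\pm O(\sqrt\delta)\,|E| .\tag{13}$$

### 6.2 Upper bound

Take an optimal partition of the vertices into three parts, one for each terminal. Let the part containing $v_\ell$ order at the multiples of $1+\ell\delta$. For $e=uv$ let $S_e=S_u\cup S_v$.

In (12), the first term is at most $|E|+\mathrm{cut}^*$. The second is at most $8W\delta^2|E|=8\sqrt\delta\,|E|$. The third is zero.

### 6.3 Lower bound

Let $S$ be any schedule. We may assume that (12) is at most $3|E|$, since otherwise there is nothing to prove.

Choose $t$ uniformly in one period. Independently, cut the time axis into slots of length $\sigma=\delta/4$ with a uniformly random shift. Partition the vertices according to the slot that contains $p_v(t)$.

**The terminals are usually separated.** Fix two terminals $v$ and $v'$, and let $Q=\{t:|p_v(t)-p_{v'}(t)|<\sigma\}$. Let $\Omega$ be an interval of length $J=1/(8\delta)$ at a uniformly random position. Call $\Omega$ *regular* if every gap of $v$ or $v'$ that meets it has length within $\delta^2$ of $\theta_v$ or $\theta_{v'}$, respectively.

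A gap whose length $L$ deviates by $y>\delta^2$ satisfies $L+J\le y+2+J\le\delta^{-5}y^2$. By (12), the squared deviations of the terminals' gaps sum to at most $3\delta^6$ per unit time. As in Step 1 of Section 4.2, it follows that $\Omega$ is irregular with probability at most $3\delta$.

Suppose that $\Omega$ is regular, and that $t_1<t_2$ are points of $Q\cap \Omega$ in different gaps of $v$. Then $p_v(t_2)-p_v(t_1)$ is a sum of $j\ge1$ gap lengths, and $p_{v'}(t_2)-p_{v'}(t_1)$ is a sum of $j'\ge0$ gap lengths. All these gaps meet $\Omega$, so $j,j'\le2J$. Hence
$$|j\theta_v-j'\theta_{v'}|<2\sigma+4J\delta^2=\delta .$$
If $j=j'$, the left side is at least $\delta$. If $j\ne j'$, it is at least $1-2J\cdot2\delta=1/2$. Both cases are contradictions.

So when $\Omega$ is regular, $Q\cap \Omega$ lies in a single gap of $v$ and has measure at most $2$. Therefore $\Pr[t\in Q]\le2/J+3\delta=19\delta$. Summing over the three pairs, the partition separates all the terminals with probability at least $1-57\delta$.

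**Components usually order in the same slot as their products.** Call an incidence $(e,v)$ *bad* if either

1. $t-p_v(t)>\theta_v+\delta$, or
2. $p_e(p_v(t))$ and $p_v(t)$ lie in different slots.

The first event has probability
$$\frac1\Lambda\sum_{\text{gaps of }v}(L-\theta_v-\delta)^+\le\frac1{\delta\Lambda}\sum_{\text{gaps of }v}(L-\theta_v)^2 .$$
The second has probability at most $\langle p_v-p_e\circ p_v\rangle/\sigma$. Using (12) and $\omega_v\ge W\deg(v)$, the expected number of bad incidences is at most
$$\frac{3|E|}{W\delta}+\frac{3|E|}{2W\sigma}=9\sqrt\delta\,|E| .$$

**Counting setups.** If neither incidence of $e$ is bad, then $e$ orders at least once in $[t-1-4\delta,\,t]$. If in addition its endpoints lie in different parts, it orders at least twice there. Taking expectations,
$$(1+4\delta)\sum_ef_e\ \ge\ |E|+(1-57\delta)\,\mathrm{cut}^*-18\sqrt\delta\,|E| .$$
With (12), this completes the proof of (13).

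### 6.4 Conclusion of the proof

Fix $\delta$ so that the error in (13) is at most $\kappa|E|/2$. We have $\mathrm{OPT}=O(\delta^{-6}|E|)$. So, for a sufficiently small constant $\varepsilon_0$, a $(1+\varepsilon_0)$-approximation of $\mathrm{OPT}$ determines $\mathrm{cut}^*$ within $\kappa|E|$. This proves part (a).

For part (b), delete the components, give product $v$ the holding rate $2\omega_v$, and set
$$K(U)=\sum_{v\in U}K_v+\bigl|\{e\in E:e\cap U\ne\emptyset\}\bigr| .$$
This function is monotone and submodular. A schedule of the new instance costs exactly as much as its extension to the network by $S_e=S_u\cup S_v$ for each $e=uv$. The upper bound used a schedule of this form, and the lower bound holds for all schedules. So (13) holds for the new instance too. ∎
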